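\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Hur}{\mathrm{Hur}}
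\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\title{Wildly ramified covers and Riemann's existence theorem up to homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $X$ be a smooth projective curve over an algebraically closed field of characteristic $p$, and let $G$ be any finite group. For every prime $\ell\ne p$, we determine the mod $\ell$ cohomology of the stack of all $G$-Galois covers of $X$, in which conductors are unbounded and branch points move and collide. It is the cohomology of the space of continuous maps from a topological surface to an orbit space attached to $G$, exactly as in characteristic $0$. The proof uses a Galois action on covers to erase the branch points, followed by tilting. As a corollary, the purely wild covers of the line with a perfect quasi-$p$ group $G$ realize the cohomology of the double loop space of Quillen's plus construction $BG^+$, away from $p$.

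\smallskip\noindent
2020 Mathematics Subject Classification: 14H30, 14D23, 14G45.
\end{abstract}

\section{Introduction.}

Let $X$ be a smooth projective connected curve over an algebraically closed field $k$ of characteristic $p>0$, and let $G$ be a finite group. If $p\nmid |G|$, Grothendieck \cite{SGA1} showed that Riemann's existence theorem holds over $k$: the $G$-Galois covers of $X$ are classified by maps from a punctured surface to $BG$. This fails when $p$ divides $|G|$. A cover in characteristic $0$ can have inseparable reduction, and a wildly ramified cover need not lift. Pries \cite[Corollary 3.6]{Pr} showed that, once a cover with a given non-empty branch locus exists, the Hurwitz space for that branch locus has infinitely many components.

The group $\ZZ/p$ suggests what might survive. The covers $y^p-y=f$ lie in infinitely many Hurwitz spaces, according to the poles of $f$. However, the family $y^p-y=\lambda f$ contracts their union to the trivial cover. In the same way, the covers of large conductor in \cite{Pr} are obtained from a given cover by a deformation whose special fibre is singular. It is therefore natural to put all covers into one stack in which such deformations are allowed. We prove that, for every $G$, this stack has the cohomology that topology predicts.

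Fix a positive integer $n$ prime to $p$. Let $\cF$ be the set of subgroups of $G$ of the form $P\rtimes\mu_m$, with $P$ a $p$-group and $m\mid n$. A {\it family of covers} over a $k$-algebra $R$ is a $G$-torsor on a fibrewise dense open subset of $X_R$ whose local monodromy group at every point of $X_R$ lies in $\cF$. We may also prescribe tame monodromy $\gamma_b\in G$ at the points $b$ of a finite set $B$. Let $\Hur$ be the stack of these families (Definition \ref{Dhur}). Suppose $B$ is empty. If $n$ is the prime-to-$p$ part of $|G|$, the $k$-points of $\Hur$ are {\it all} the $G$-Galois covers of $X$. If $n=1$, they are the {\it purely wild} covers, those whose inertia groups are $p$-groups.

On the topological side, let $E$ be the universal $G$-complex with stabilizers in $\cF$, and let $\Theta=E/G$. Let $\Sigma$ be a compact oriented surface of the same genus as $X$, with a boundary circle for each $b\in B$. Let $\Map_\gamma(\Sigma,\Theta)$ be the space of maps which restrict to the loops $\gamma_b$ on the boundary. Throughout, $\ell$ is any prime other than $p$; it may divide $|G|$.

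\vspace{.1in}
\noindent{\bf Theorem \ref{Tmain}.}
{\it There is a natural map $\Hur\to\Map_\gamma(\Sigma,\Theta)$ whose homotopy fibres have the $\FF_\ell$-cohomology of a point. In particular,
$$H^*(\Hur,\FF_\ell)\simeq H^*(\Map_\gamma(\Sigma,\Theta),\FF_\ell).$$}

If $p\nmid|G|$ and $n=1$, then $\Theta=BG$ and this is Grothendieck's theorem. Corollary \ref{Cconn} gives the same description for the substack of connected covers. We state two further consequences.

\vspace{.1in}
\noindent{\bf Corollary \ref{Cfinite}.}
{\it The stack $\Hur$ has finitely many connected components and finite cohomology groups, and these are the same as in characteristic $0$. If $\ell\nmid|G|$, every component has the $\FF_\ell$-cohomology of a point.}

\vspace{.1in}
\noindent{\bf Corollary \ref{Cquasi}.}
{\it Let $G$ be a quasi-$p$ group. The deformation classes of connected purely wild $G$-Galois covers of $X$ are in bijection with $H_2(G,\ZZ)[1/p]$. If $G$ is perfect, the stack of connected purely wild $G$-Galois covers of $\PP$, unramified and trivialized over $\infty$, has the $\FF_\ell$-cohomology of $\Omega^2(BG^+[1/p])$.}

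\bigskip

Raynaud \cite{Ra} and Harbater \cite{Ha2} determined which groups occur for covers of an affine curve. Moduli of wild covers were described for $p$-groups by Harbater \cite{Ha1}, and for groups $P\rtimes\mu_m$, locally or globally, in \cite{Pr2,TY,Zh}. We know of no earlier computation of the higher cohomology of such moduli for a general group.

In characteristic $0$, the stable components of Hurwitz spaces are given by the Conway--Parker theorem \cite{FV}, and their homology stabilizes \cite{EVW,LL}. These results pass to characteristic $p$ when $p\nmid|G|$. Bianchi \cite{Bi1,Bi2} relates topological Hurwitz spaces with colliding branch points to double loop spaces. Over $\CC$, Theorem \ref{Tmain} is close in spirit to his work and to Segal's \cite{Se}; the essential new case is $p\mid|G|$ in characteristic $p$. The theorem concerns the whole stack. It does not compute the cohomology of a stratum on which the wild branch points or the conductors are fixed.

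The proof neither lifts nor reduces individual covers. In Section \ref{S3}, we show that the ways of extending a cover with group $P\rtimes\mu_m$ over an analytic region, with new branch points allowed, form an acyclic space. This combines the Galois action of \cite[Section 2]{Pr} with Runge approximation, which Raynaud used for $p$-groups in \cite{Ra}, and with the contractibility of spaces of rational functions, as in \cite{Ga}. In Section \ref{S4}, we deduce that the cohomology of $\Hur$ does not change if we forget each cover near its branch points. What remains is made only of closed sets and finite \'etale covers, and these are preserved by Scholze's tilting equivalence \cite{Sc1}. In Section \ref{S5}, we cut $X$ into pieces on which Frobenius lifts, and use tilting to carry the theorem from characteristic $0$ to characteristic $p$.

\section{Families of covers.}\label{S2}

Until Section \ref{S5.2}, the algebraically closed base field may have characteristic $p$ or $0$. Fix a compatible system of roots of unity in it. Limits, colimits and fibres of spaces and groupoids are taken in the homotopy sense, and a sheaf is a sheaf of spaces \cite{HTT}. We write $BG$ also for the stack of $G$-torsors.

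\subsection{The Hurwitz stack.}

Let $\cI$ be the set of subgroups $I=P\rtimes T$ of $G$, where $P$ is a $p$-group and $T$ is cyclic of order prime to $p$. Both $\cI$ and its subset $\cF$ are closed under conjugation and under taking subgroups. For $I\in\cI$, let $I^\circ$ be the preimage of the $n$-torsion of $T$, and let $\overline I=I/I^\circ$. A subgroup of $I$ lies in $\cF$ exactly when it is contained in $I^\circ$.

Let $V$ be quasi-compact, quasi-separated and \'etale over $X_R$. Call a quasi-compact open subset of $V$ {\it big} if it is dense in every fibre over $R$. Since $V$ is smooth over $R$, a locally constant function on a big open subset extends uniquely to $V$. Hence restriction of finite \'etale covers to a big open subset is fully faithful. It follows that the groupoids
$$\cM_G(V)=\colim_{V'\subset V\ \mathrm{big}}BG(V')$$
form a stack, containing $BG$ as a full substack. We call its sections {\it generic torsors}. It also follows that a big open subset has connected preimage in each strict henselization of $V$. So a generic torsor has a {\it local monodromy group} at each geometric point. Let $\cH\subset\cM_G$ be the substack on which all these groups lie in $\cF$.

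A {\it marking} is a finite set $B\subset X$, possibly empty, with elements $\gamma_b\in G$ of order prime to $p$. Each $\gamma_b$ defines a Kummer $G$-torsor on a punctured neighborhood of $b$. Suppose $F$ is a sheaf with a map $BG\to F$. Let $F^\gamma$ be the sheaf on $X_R$ of sections of $F$ away from $B$, identified with these Kummer torsors on punctured \'etale neighborhoods of $B$. Its stalks along $B$ are points.

\begin{definition}\label{Dhur}
The {\it Hurwitz stack} is $\Hur(R)=\Gamma(X_R,\cH^\gamma)$.
\end{definition}

This functor commutes with filtered colimits of rings, so it is the colimit of the affine schemes of finite type which map to it. Its cohomology is the derived limit of their \'etale cohomology. Its connected components are the classes of covers under deformation over connected varieties. When $B$ is empty, $\Hur$ contains all families of smooth $G$-Galois covers with inertia groups in $\cF$. It also contains the singular deformations of such covers in \cite[Theorem 3.2]{Pr}.

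\subsection{The comparison map.}

The $G$-CW complex $E$ has stabilizers in $\cF$, and $E^H$ is contractible for each $H\in\cF$. This determines $E$ up to equivariant homotopy. The space $\Theta=E/G$ is the classifying space of the finite category of $G$-sets $G/H$ with $H\in\cF$. Let $N\subset G$ be the subgroup generated by the members of $\cF$.

\begin{lemma}\label{Ltheta}
We have $\pi_1(\Theta)=G/N$. Each $\pi_i(\Theta)$ is finite, and a prime dividing its order divides $|G|$ and differs from $p$. The map $BG\to\Theta$ is an isomorphism on $\ZZ[1/pn]$-homology.
\end{lemma}

\begin{proof}
The group $G/N$ acts freely on $E/N$, which is simply connected because $N$ is generated by stabilizers \cite{Ar}. The homology groups of $E/N$ are finitely generated. Let $N_q$ be a Sylow $q$-subgroup of $N$, where $q=p$ or $q\nmid|G|$. Then $N_q\in\cF$, so $E/N_q$ is contractible. By transfer, $\widetilde H_*(E/N,\ZZ_{(q)})=0$. Serre's Hurewicz theorem now gives the second statement. The third holds because the fibres of $EG\times_GE\to E/G$ are spaces $BH$ with $H\in\cF$.
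\end{proof}

Let $\Omega=\coprod_{I\in\cI}G/I$. For a non-empty finite set $J\subset\{0,1,2,\ldots\}$, let $\cB_J$ be the action groupoid of $G$ on $\Omega^{J-\{0\}}$. If $0\in J$, put $\cH_J=\cR_J=\cB_J$. If $0\notin J$, write $\cB_J=\coprod BI$, with each $I\in\cI$, and put
$$\cH_J=\coprod\cP_I,\qquad \cR_J=\coprod B\overline I,\qquad\text{where }\cP_I=\cM_I\times_{\cM_{\overline I}}B\overline I.$$
Thus a section of $\cH_J$ is a section of $\cH$ with a generic reduction of structure group to a member of $\cI$ for each $j\in J-\{0\}$. It is required to be unramified if $0\in J$. Both diagrams are contravariant in $J$, and there is a map $\cH_J\to\cR_J$.

\begin{lemma}\label{Lcolim}
As spaces, $\colim\cR_J\simeq\Theta$. As \'etale sheaves, $\colim\cH_J\simeq\cH$.
\end{lemma}

\begin{proof}
The colimit of the sets $\Omega^J$ with $0\notin J$ is the infinite join $\Omega^{*\infty}$. Its $H$-fixed set is contractible for every $H\in\cI$. For $I\in\cI$, the $I$-space $E$ is equivalent to $E\overline I$, so $E/I\simeq B\overline I$. Hence $\cR_J\simeq(\Omega^J\times E)/G$ for $0\notin J$, and these spaces have colimit $(\Omega^{*\infty}\times E)/G\simeq\Theta$. Including the other $J$ forms a pushout along the equivalence $EG\times_G\Omega^{*\infty}\to BG$.

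Now consider a germ of $\cH$ with local monodromy group $H$. The fibre of $\colim\cH_J$ over it is the infinite join of the non-empty set $\Omega^H$, joined with one more point if the germ is unramified. This is contractible.
\end{proof}

We obtain a map from $\cH$ to the constant sheaf $\Theta$. The homotopy groups of $\Theta$ are finite and prime to $p$. All the geometric fibres below have cohomological dimension at most $2$ for such coefficients. So each homotopy group of a space of sections is computed by a finite stage of the Postnikov tower of $\Theta$. By induction up that tower, the usual base change, comparison and limit theorems for finite covers and constructible sheaves apply to $\Theta^\gamma$.

In particular, $R\mapsto\Gamma(X_R,\Theta^\gamma)$ is a constant sheaf, by proper base change. Lifting $(X,B)$ to characteristic $0$, and using tame specialization \cite[XIII]{SGA1} and comparison over $\CC$, identifies its value with $\Map_\gamma(\Sigma,\Theta)$. This defines the {\it comparison map}
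$$c:\Hur\longrightarrow\Map_\gamma(\Sigma,\Theta).$$

\subsection{Analytic families.}

Let $K$ be $\CC$, or a complete algebraically closed non-trivially valued field of residue characteristic $p$. A {\it test ring} is the ring $R$ of bounded elements in a product of complete algebraically closed extensions of $K$. We make the usual restriction on cardinalities.

The Berkovich spectrum $S$ of $R$ is the Stone--\v Cech compactification of the index set, and we use $S$ to denote the test object. For $s\in S$, the ring $R_s$ of germs at $s$ is the ring of bounded elements in an ultraproduct of fields. So it is a valuation ring with algebraically closed fraction field, and its residue field $K_s$ is complete.

We consider functors $\cY$ from test rings to spaces. The word {\it locally} refers to open and closed subsets of $S$, and we invert maps which are equivalences on all stalks. Put
$$R\Gamma(\cY)=\lim_{S\to\cY}C(S,\FF_\ell),$$
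where $C$ denotes continuous functions. Test rings form a basis for the arc-topology. By descent \cite{Sc2,Sc3} and comparison \cite{Be}, this definition gives the \'etale cohomology of a variety or of an analytic space over $K$. Passing to colimits, it also gives the cohomology of $\Hur$ and of the fibres of $c$.

A map $\cY\to\cY'$ is {\it acyclic} if $R\Gamma(S)\to R\Gamma(\cY\times_{\cY'}S)$ is an isomorphism for every $S\to\cY'$. The following properties are formal.
\begin{description}
\item[(A1)] Acyclic maps induce isomorphisms on cohomology. They are stable under base change, composition, retracts and filtered colimits.
\item[(A2)] Acyclicity can be checked after a locally surjective base change.
\item[(A3)] If $f$ and $g\circ f$ are acyclic, then so is $g$.
\end{description}
The closed unit disc and the interval $S\mapsto C(S,[0,1])$ are acyclic over $K$. By the K\"unneth formula, so is any colimit of varieties which has the cohomology of a point. Thus $c$ is acyclic if and only if its fibres have the cohomology of a point.

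For a curve $X$ over $K$, let $|X_S|$ be the compact Hausdorff space underlying the Berkovich analytification of $X_R$. Its fibre $X_s$ is the analytic curve over $K_s$. If $K=\CC$, then $|X_S|=S\times X(\CC)$.

An \'etale sheaf $F$ on $X_R$ gives a sheaf on $|X_S|$, again denoted $F$, by pulling back to the analytic \'etale site and restricting to open sets. Its stalk at $x$ is the space of homotopy fixed points of the algebraic stalk under the Galois group of the completed residue field of $x$. For a closed set $Z\subset|X_S|$, let $F(Z)$ be the functor which sends $S'\to S$ to the space of germs of sections along $Z_{S'}$. We write $F(X)$ when $Z=|X_S|$. By compactness, the stalk of $F(Z)$ at $s$ is the space of sections over $Z_s$.

The stacks $\cM_G$ and $BG$ have the same stalk at the generic point of $X_{K_s}$. This gives the following description.
\begin{quote}
$(*)$ A section of $\cM_G$ over $Z_s$ is a branched analytic $G$-cover of a neighborhood of $Z_s$ in $X_s$, with the following extra data. At each $K_s$-point $x\in Z_s$, its germ is lifted to a generic torsor on the henselization of $X_{R_s}$ at $x$. All but finitely many of these lifts are unramified.
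\end{quote}

\begin{lemma}\label{Lgaga}
For $F=\cM_G$, $\cH^\gamma$ or $\Theta^\gamma$, the functor $F(X)$ agrees with the functor of algebraic global sections. The same holds for generic torsors under a twisted finite group. In particular, $\cH^\gamma(X)=\Hur$.
\end{lemma}

\begin{proof}
We compare stalks at $s$. By proper base change over the strictly henselian ring $R_s$, the algebraic stalk is the space of sections over $X_{K_s}$; for stacks with ind-finite automorphism groups this is \cite[VII.2.2.11]{Gi}. For generic torsors, these sections are described by $(*)$ with algebraic covers in place of analytic ones. The two descriptions agree by GAGA for finite covers. For $\Theta^\gamma$, use the comparison theorem.
\end{proof}

\section{Galois action and approximation.}\label{S3}

The lifts of a cover through an abelian normal subgroup $A$ form a principal homogeneous space under the twisted $A$-covers; compare \cite[Lemma 2.3]{Pr}. We first study these abelian covers and then use induction.

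We use the following form of Runge's theorem. A closed set $Z_s\ne X_s$ has arbitrarily small affinoid neighborhoods \cite{FM}, or Stein neighborhoods if $K=\CC$. An analytic section of an algebraic vector bundle near $Z_s$ is a uniform limit on $Z_s$ of rational sections with no poles on $Z_s$.

\begin{lemma}\label{Labelian}
Let $r$ be a prime, let $T$ be cyclic of order $m$ prime to $pr$, and let $A$ be a finite $\FF_r[T]$-module. Let $\theta$ be a generic $T$-torsor on $X_R$, and let $\cA$ be the stack of generic torsors under the twist of $A$ by $\theta$. For every closed $Z\subset|X_S|$, the map $\cA(X)\to\cA(Z)$ is locally surjective and acyclic.
\end{lemma}

\begin{proof}
By Maschke's theorem and (A1), we may assume $A=\FF_r[T]$. Locally on $S$, the torsor $\theta$ is a Kummer cover $Y:y^m=a$, and $\cA$ classifies generic $\ZZ/r$-torsors on $Y$.

Let $\varphi:\GG\to\GG$ be $z\mapsto z^p-z$ on $\GG_a$ if $r=\operatorname{char}K$, and $z\mapsto z^r$ on $\GG_m$ otherwise. We write $\GG$ multiplicatively in both cases. Call a set {\it convex} if it is stable under $(u,v)\mapsto(1-\lambda)u+\lambda v$, where $\lambda\in[0,1]$ if $K=\CC$ and $|\lambda|\le1$ otherwise. Choose an open disc $D$ around the identity of $\GG$, so small that $\varphi$ maps it isomorphically onto a convex set.

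\smallskip\noindent{\it Step 1: surjectivity.}
Take a section over $Z_s$, described as in $(*)$. By Lemma \ref{Lgaga}, we may assume $Z_s\ne X_s$. The analytic cover has an equation $\varphi(z)=f$, where $f$ is meromorphic on the normalization of $Y_s$ above a neighborhood of $Z_s$. Choose a rational function with the same principal parts there if $\GG=\GG_a$, or the same divisor there if $\GG=\GG_m$. Correcting it by Runge's theorem gives a rational function $f'$ such that $f/f'$ takes values in $\varphi(D)$ above $Z_s$. So $f'$ defines the same cover near $Z_s$.

Keep the given lifts at the points of $Z_s$. At the other points, use a lift of the equation $\varphi(z)=f'$ to $R_s$. By $(*)$ and Lemma \ref{Lgaga}, these data define the required global section.

\smallskip\noindent{\it Step 2: the kernel.}
Each fibre is now locally a translate of the kernel $\cN$, which classifies generic torsors trivialized near $Z$. We must show that $\cN\to S$ is acyclic.

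Let $S_0$ be the closed set where $Z_s=X_s$. Every section of $\cN$ is uniquely trivial near $S_0$, so $\cN$ is the pushout of $S$ and $\cN|_{S-S_0}$ along $S-S_0$. It therefore suffices to work locally on $S-S_0$. So assume that $X_R$ has a section $\infty$ disjoint from $Z$. Multiplying $a$ by an $m$th power, we may take $Y$ finite and flat over $X_R-\infty$.

\smallskip\noindent{\it Step 3: equations for the kernel.}
Let $\cU$ be the functor of $\GG$-valued functions $f$ on $Y$ which are defined over a big open set containing $Z$ and take values in $\varphi(D)$ above $Z$. The solution of $\varphi(z)=f$ with values in $D$ is a trivialization near $Z$. This defines a map $\cU\to\cN$, and we claim that it is locally surjective.

Take a germ of $\cN$ at $s$. The torsor and $\theta$ are defined on the complement of finitely many sections of $X_{R_s}$. At each point of $Z_s$ lying on one of these sections, the trivialization is an algebraic one over a big open subset of the henselization. Use it to glue in the trivial torsor there. We obtain an \'etale $\ZZ/r$-torsor on $Y$, over an affine open set containing $Z_s$, with an analytic section near $Z_s$.

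This torsor is a $\GG$-torsor $L$ with a trivialization of $\varphi_*L$. The analytic section is a section $z$ of $L$ with $\varphi(z)=1$. Here $L$ is trivial if $\GG=\GG_a$, and is a line bundle otherwise. By Runge's theorem there is a rational section $g$ of $L$ on $Y_s$, defined on each component, with $z/g\in D$ above $Z_s$. Lift $g$ to $R_s$. By compactness, $z/g\in D$ above $Z$ over a neighborhood of $s$. Then $\varphi(g)^{-1}\in\cU$ maps to the given germ, proving the claim.

Let $f_0\in\cU$, with solution $z_0\in D$ near $Z$. An isomorphism between the torsors of $f_0$ and $f$ is a rational $\GG$-valued function $g$ with $f=f_0\varphi(g)$. It respects the trivializations exactly when $g$ is regular near $Z$ and $gz_0\in D$ there. So the fibre of $\cU\to\cN$ through $f_0$ is the functor of such $g$.

\smallskip\noindent{\it Step 4: convexity.}
Let $\cC$ be $\cU$ or one of these fibres. By (A2) and (A3), it suffices to prove that $\cC$ is acyclic over its base. If $\GG=\GG_a$, then $\cC$ is convex, and scaling contracts it.

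If $\GG=\GG_m$, then $\cC$ is convex apart from the condition that its members do not vanish identically on a component of a fibre of $Y$. Write $\cC=\colim\cC_d$, where $\cC_d$ consists of the functions of degree at most $d$ on each such component. Choose a function $h$ on $X_R-\infty$ with a pole of constant order greater than $d$. For a small non-zero $\epsilon\in K$, the function $g_0=1+\epsilon h$ lies in $\cC$. If $g\in\cC_d$, then $(1-\lambda)g+\lambda g_0$ vanishes on no component, since $g$ and $g_0$ have different degrees there. So $\cC_d\to\cC_{d'}$ is homotopic over the base to a constant map when $d'$ is large. Hence $\cC$ is acyclic.
\end{proof}

\begin{proposition}\label{Pextend}
Let $I\in\cI$ and let $Z\subset Z'$ be closed in $|X_S|$. Then the following map is acyclic:
$$\cP_I(Z')\longrightarrow\cP_I(Z)\times_{B\overline I(Z)}B\overline I(Z').$$
\end{proposition}

\begin{proof}
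We first show that, for any group $I=P\rtimes T$ as above and any quotient $I'$ of $T$, the map
\begin{equation}\label{Eglobal}
\cM_I(X)\longrightarrow\cM_I(Z)\times_{\cM_{I'}(Z)}\cM_{I'}(X)
\end{equation}
is locally surjective and acyclic. Factor $I\to I'$ into quotient maps with elementary abelian kernel $A$. As long as the Sylow $p$-subgroup is non-trivial, take $A$ to be the $p$-torsion of its center. After that the group is cyclic, and we take $A$ of prime order. By (A1), it suffices to treat one such step. The conjugation action on $A$ is of the kind considered in Lemma \ref{Labelian}.

Over $R_s$, a global generic torsor is a torsor over the local ring $O$ of $X_{R_s}$ at the generic point of the closed fibre. The obstruction to lifting it through $A$ lies in a direct summand of a sum of copies of $H^2(O',\ZZ/r)$, with $O'$ finite \'etale over $O$. This group vanishes by Artin--Schreier theory if $r=\operatorname{char}K$.

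Otherwise, it is the $r$-torsion in the Brauer group of the semilocal ring $O'$. Now $O$ is a valuation ring, so $O'$ is a product of Pr\"ufer domains. Their fraction fields are function fields of curves over an algebraically closed field. A Severi--Brauer scheme over $O'$ has a generic section by Tsen's theorem, and this section extends by the valuative criterion. So the obstruction vanishes in this case too.

Choose a global lift. The Galois action identifies the lifts over $X$ with $\cA(X)$ and the lifts over $Z$ with $\cA(Z)$. The claim about (\ref{Eglobal}) now follows from Lemma \ref{Labelian}.

Apply the claim to $\overline I\to1$. It shows that any $\overline I$-torsor on $Z'$ is, locally on $S$, the restriction of a global generic torsor $\theta$. Let $\cY(X)$, $\cY(Z')$ and $\cY(Z)$ be the functors of lifts of $\theta$ to a generic $I$-torsor. By (\ref{Eglobal}), the maps from $\cY(X)$ to $\cY(Z')$ and to $\cY(Z)$ are acyclic. So $\cY(Z')\to\cY(Z)$ is acyclic by (A3), and the proposition follows from (A2).
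\end{proof}

\section{Forgetting the branch points.}\label{S4}

We now take the colimits of Lemma \ref{Lcolim} among sheaves on the topological space $|X_S|$. It is still true that $\colim\cH_J=\cH$. Indeed, a germ can be ramified only at a $K_s$-point of a fibre, where the stalk is the \'etale stalk. Over an unramified germ, the join in the proof of Lemma \ref{Lcolim} is a cone.

The other colimit is a new sheaf
$$\cR=\colim\cR_J\quad\text{on }|X_S|,$$
and we have maps $\cH\to\cR\to\Theta$. Informally, a section of $\cR$ is an \'etale $G$-torsor on part of the curve. On the rest it retains only the $\overline I$-quotients of local reductions to subgroups $I$. The important point is that $\cR$ is built from the topological space and its finite \'etale covers alone.

To include the marking, replace $\cH_{\{0\}}=\cR_{\{0\}}$ by $(BG)^\gamma$, and give all the other terms empty stalks along $B$. The colimits are then $\cH^\gamma$ and $\cR^\gamma$.

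We need an explicit model for sections of a colimit. Let $(F_J)$ be one of these two diagrams, with colimit $F$. For a finite partition of unity $t=(t_0,t_1,\ldots)$ on $|X_S|$, put
$$Z_J=\{x : t_j(x)=\max\nolimits_i t_i(x)\text{ for all }j\in J\}.$$
Let $\cE_F$ be the functor of pairs $(t,\sigma)$, where $\sigma$ is a compatible family of sections $\sigma_J\in F_J(Z_J)$. The $\sigma_J$ glue to a section of $F$. The next proof is a flexible sheaf argument in the style of Gromov \cite{Gr}.

\begin{lemma}\label{Lmodel}
The map $\cE_F\to F(X)$ is acyclic.
\end{lemma}

\begin{proof}
For a compact space $W$ over $|X_S|$, define $\cE(W)$ in the same way, using partitions of unity on $W$ and the pullbacks of the $F_J$. For a closed set $Z\subset|X_S|$, let $F'(Z)$ be the realization of the simplicial groupoid $\cE(Z\times\Delta^\bullet)$. Sections of $F$ over $Z\times\Delta^q$ are the same as sections over $Z$, so there is a map $F'\to F$. We show that it is an equivalence on each fibre $X_s$.

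An element of $\cE$ on a closed subset extends to a neighborhood, by Tietze's theorem and the definition of germs. In particular, an element on $(Z'\times\partial\Delta^q)\cup(Z\times\Delta^q)$, where $Z'$ is a closed neighborhood of $Z$, extends to $Z'\times\Delta^q$ after shrinking $Z'$. Hence $F'(Z)=\colim F'(Z')$ over such neighborhoods.

Next, for any closed sets $Z\subset Z'$, restriction is a Kan fibration. To see this, write $\Delta^q=\Lambda\times[0,1]$, with horn $\Lambda\times\{0\}$. An element on $(Z'\times\Lambda)\cup(Z\times\Delta^q)$ extends to a neighborhood. Pull it back by $(x,u,v)\mapsto(x,u,\chi(x)v)$, where $\chi:Z'\to[0,1]$ equals $1$ on $Z$ and is supported close to $Z$. This gives the required extension. Realization preserves pullbacks along Kan fibrations \cite[A.5]{SAG}, so
$$F'(Z_1\cup Z_2)=F'(Z_1)\times_{F'(Z_1\cap Z_2)}F'(Z_2).$$
These two properties say that $F'$ is a sheaf \cite[7.3.4.9]{HTT}.

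Let $O_J$ be the open subset of the infinite simplex where all maximal coordinates have their index in $J$. It is star-shaped. The stalk $F'_x$ is the singular complex of the topological stack glued from the charts $O_J\times F_{J,x}$. By subdivision of simplices, it is $\colim F_{J,x}=F_x$. Since $X_s$ has finite covering dimension, $F'\to F$ is an equivalence on $X_s$ \cite[7.2]{HTT}.

So $F(X)$ is the realization of the functors $\cE_q:S\mapsto\cE(|X_S|\times\Delta^q)$. Contracting $\Delta^q$ to a vertex shows that $\cE_F=\cE_0\to\cE_q$ is a $[0,1]$-homotopy equivalence over $F(X)$. After any base change $S\to F(X)$, all the $\cE_q$ therefore have the same cohomology as their realization, which is $S$.
\end{proof}

\begin{proposition}\label{Pforget}
The map $\Hur=\cH^\gamma(X)\to\cR^\gamma(X)$ is acyclic.
\end{proposition}

\begin{proof}
By Lemma \ref{Lmodel} and (A3), it suffices to show that $\cE_{\cH^\gamma}\to\cE_{\cR^\gamma}$ is acyclic. Fix $(t,\sigma)$ in the target. Only finitely many $Z_J$ are non-empty. We lift the sections $\sigma_J$ in order of decreasing $|J|$.

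When we reach $J$, the earlier choices determine a lift of $\sigma_J$ on the closed set $\partial Z_J=\bigcup_{J'\supsetneq J}Z_{J'}$. So the functor of lifts is a finite tower of base changes of the maps
$$\cH_J(Z_J)\longrightarrow\cH_J(\partial Z_J)\times_{\cR_J(\partial Z_J)}\cR_J(Z_J).$$
If $0\in J$, this map is an isomorphism. Otherwise $Z_J$ avoids $B$, and $\sigma_J$ divides it into closed pieces on which $\cH_J\to\cR_J$ is a single map $\cP_I\to B\overline I$. Now apply Proposition \ref{Pextend}.
\end{proof}

\begin{corollary}\label{Czero}
Over every algebraically closed field of characteristic $0$, the fibres of $c$ have the $\FF_\ell$-cohomology of a point. If $\operatorname{char}K=0$, then $\cR^\gamma(X)\to\Theta^\gamma(X)$ is acyclic.
\end{corollary}

\begin{proof}
If $K=\CC$, each $\cR_J$ is a constant sheaf away from $B$. So $\cR^\gamma=\Theta^\gamma$ by Lemma \ref{Lcolim}, and $c$ is acyclic by Proposition \ref{Pforget}.

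In general, $(X,B)$ descends to an algebraically closed subfield which embeds in $\CC$. The fibres of $c$ are colimits of varieties, so their cohomology is invariant under extension of algebraically closed fields. This proves the first statement. The second follows from the first by Proposition \ref{Pforget} and (A3).
\end{proof}

\section{Changing the characteristic.}\label{S5}

From now on $K$ is non-archimedean. We cannot tilt Corollary \ref{Czero} directly, because the Frobenius of $X$ does not usually lift. It does lift on an affine open subset and on each residue disc, so we first prove versions of the corollary for these pieces.

\subsection{Cutting out residue discs.}

Following \cite{Sc3}, a uniform Banach $K$-algebra is {\it strictly totally disconnected} if its spectrum is profinite and its completed residue fields are algebraically closed. Test rings are examples. A functor on such algebras is {\it finitary} if it commutes with finite products and completed filtered colimits.

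For a closed set $Z\subset|X_K|$, the functors $\cR^\gamma(Z)$ and $\Theta^\gamma(Z)$ are defined on these algebras and are finitary. This is because the compact spaces $|X_S|$, their finite \'etale covers and their \'etale cohomology are all compatible with such limits.

\begin{lemma}\label{Lfibres}
A map of finitary functors is acyclic if its fibre over every complete algebraically closed field has the $\FF_\ell$-cohomology of a point.
\end{lemma}

\begin{proof}
We use three results from \cite[Sections 4--6]{Sc3}. Finitary functors are arc-sheaves. The localization $L$ which makes a sheaf of complexes invariant under the unit disc preserves finitary sheaves and commutes with pullback. Over a complete algebraically closed field of residue characteristic $p$, every finitary disc-invariant sheaf of complexes of $\FF_\ell$-modules is constant.

Let $\cY\to S$ be a base change of the given map, and let $C$ be the cone of $\FF_\ell[\cY]\to\FF_\ell$ over $S$. This sheaf is finitary. The restriction of $LC$ to each $K_s$ is constant, and its dual is zero by hypothesis. So $LC$ vanishes on all fields. Being finitary, it is zero. Thus $R\mathrm{Hom}(C,\FF_\ell)=R\mathrm{Hom}(LC,\FF_\ell)=0$.
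\end{proof}

Mark $\PP$ at $\infty$, and possibly also at $0$. For $F=\cR$ or $\Theta$, let $\cD_\rho(F)$ be the fibre of
$$F^\gamma(\PP)\longrightarrow F^\gamma(\{|z|\ge\rho\})$$
over the Kummer torsor of $\gamma_\infty$. It classifies sections on the open disc $|z|<\rho$ which are identified with that torsor on an outer annulus. We say that {\it the disc statement holds over $K$} if $\cD_1(\cR)\to\cD_1(\Theta)$ is acyclic for every such marking.

Suppose $X$ has good reduction. Choose a non-empty finite set of residue discs, each with a coordinate $z$. Assume that every point of $B$ is the center $z=0$ of one of them. Let $X^\circ$ be the complementary affinoid.

\begin{lemma}\label{Lcut}
If the disc statement holds over $K$, then the following map is acyclic:
$$\cR^\gamma(X)\longrightarrow\cR(X^\circ)\times_{\Theta(X^\circ)}\Theta^\gamma(X).$$
\end{lemma}

\begin{proof}
By Lemma \ref{Lfibres}, after enlarging $K$ it suffices to consider the fibre over a $K$-point. Let $\sigma\in\cR(X^\circ)$ be its first component. We claim that $\sigma$ is isomorphic in $\cR$ to a Kummer $G$-torsor on a thin annulus $\rho<|z|<1$ in each of the chosen discs.

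Let $\xi\in X^\circ$ be the point corresponding to the generic point of the reduction. The germ of $\sigma$ at $\xi$ comes from some $\cR_{\{j\}}$, hence from a $G$-torsor or from an $\overline I$-torsor. An $\overline I$-torsor over a field containing $K$ lifts to $T$ by Kummer theory, and so lifts to $I=P\rtimes T$. In either case, $\sigma$ comes from an \'etale $G$-torsor near $\xi$.

A neighborhood of $\xi$ contains a thin annulus in each disc. By semistable reduction, the preimage of a sufficiently thin one is a disjoint union of annuli. The stabilizer $I$ of one of these fixes its ends, and acts on the leading coefficient of a coordinate by a character whose kernel is a $p$-group. So $I=P\rtimes T$ lies in $\cI$, and the torsor reduces to an $I$-torsor $\tau$ on the annulus.

The $T$-quotient of $\tau$ is a Kummer torsor \cite[6.3]{Be}. Inducing it along $T\subset I$ gives an $I$-torsor with the same $\overline I$-quotient as $\tau$. The two become isomorphic in $\cR_{\{1\}}$, and hence in $\cR$. This proves the claim.

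The functor of extensions of $\sigma$ to $X$ is therefore a product of functors $\cD_1(\cR)$, one for each disc. The same holds, compatibly, for the image of $\sigma$ in $\Theta$. So the fibre in question is a product of fibres of maps $\cD_1(\cR)\to\cD_1(\Theta)$.
\end{proof}

\begin{proposition}\label{Plocal}
Suppose $\operatorname{char}K=0$. Then the disc statement holds over $K$, and $\cR(X^\circ)\to\Theta(X^\circ)$ is acyclic for every $X^\circ$ as above.
\end{proposition}

\begin{proof}
A punctured disc and a punctured germ have the same covers of order prime to $p$, and the same cohomology for the corresponding local systems. Hence $\Theta^\gamma(\{|z|\ge\rho\})$ is a point, and each $\cD_\rho(\Theta)$ is the constant functor $\Theta^\gamma(\PP)$. Fix a point of it, and let $\Phi_\rho$ be the fibre of $\cD_\rho(\cR)$ over that point. Since $\colim_\rho\cD_\rho(\cR)=\cR^\gamma(\PP)$, Corollary \ref{Czero} shows that $\colim_\rho\Phi_\rho$ is acyclic over $K$.

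Let $\rho>1$ lie in $|K^*|$. Let $\mathbb T$ be the inverse limit of the covers $\lambda^{1/m}$, for $p\nmid m$, of the annulus $1\le|\lambda|\le\rho$. It is acyclic and has no non-trivial Galois covers of order prime to $p$. So every map from $\mathbb T$ to $\Theta^\gamma(\PP)$ is constant.

The scaling $z\mapsto\lambda z$ preserves the Kummer torsors, using the roots of $\lambda$. It therefore gives a map $\Phi_1\times\mathbb T\to\Phi_\rho$. This is the transition map at $\lambda=1$, and is an isomorphism when $|\lambda|=\rho$. Hence the transition map is an isomorphism on cohomology after every base change. So $\Phi_1$ is acyclic, which is the disc statement.

Now mark $X$ at all the centers. By Corollary \ref{Czero}, Lemma \ref{Lcut} and (A3), the map $\cR(X^\circ)\to\Theta(X^\circ)$ becomes acyclic after base change to $\Theta^\gamma(X)$, for every $\gamma$.

A section of $\Theta$ on an annulus is determined up to homotopy by the conjugacy class of its monodromy in $G/N$. Every element of $G/N$ lifts to an element of $G$ of order prime to $p$. So each geometric point of $\Theta(X^\circ)$ extends to $\Theta^\gamma(X)$ for some $\gamma$. Since these functors are finitary, $\coprod_\gamma\Theta^\gamma(X)\to\Theta(X^\circ)$ is locally surjective. We conclude by (A2).
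\end{proof}

\subsection{Tilting.}\label{S5.2}

We return to a marked curve $X$ over $k$, with $\operatorname{char}k=p$.

\begin{theorem}\label{Tmain}
The homotopy fibres of $c:\Hur\to\Map_\gamma(\Sigma,\Theta)$ have the $\FF_\ell$-cohomology of a point. In particular, $c$ induces an isomorphism on $\FF_\ell$-cohomology.
\end{theorem}

\begin{proof}
Let $K$ be the completed algebraic closure of $W(k)[1/p]$. Its tilt $K^\flat$ contains $k$. Tilting is an equivalence between perfectoid spaces over $K$ and over $K^\flat$, and it preserves underlying topological spaces and \'etale sites \cite{Sc1}. It identifies the test rings over the two fields. It also identifies the sheaves $\cR$ and $\Theta$ on the two sides, and the map between them, since these are defined using only the topological space and the \'etale site. For the same reason, perfection in characteristic $p$ does not change them. Finally, their sections over an inverse limit of compact spaces, in the towers below, are the colimit of their sections at finite levels.

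First consider the tower of maps $z\mapsto z^p$ on $\PP_K$. Its limit is perfectoid, and its tilt is the perfection of $\PP_{K^\flat}$ \cite[Theorem 8.5]{Sc1}. This identification respects $|z|$ and the Kummer torsors $z^{1/m}$ for $p\nmid m$. So, for $F=\cR$ or $\Theta$, the functor $\cD_1(F)$ over $K^\flat$ is the colimit over $j$ of the functors $\cD_1(F)$ over $K$ with markings $\gamma^{p^j}$. By Proposition \ref{Plocal} and (A1), the disc statement holds over $K^\flat$.

Next choose a non-empty finite set $B'\subset X(k)$ containing $B$. Let $X^\circ\subset X_{K^\flat}$ be the complement of its residue discs. Lift each Frobenius twist $X^{(p^{-j})}$ to a smooth projective curve over $W(k)$, and let $X_j^\circ$ be the corresponding affinoid over $K$. Since $X-B'$ is smooth and affine, the relative Frobenius maps lift to the formal completions. They give a tower
$$\cdots\longrightarrow X_2^\circ\longrightarrow X_1^\circ\longrightarrow X_0^\circ.$$
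Modulo $p$ this is the relative Frobenius tower. So its limit is perfectoid, with tilt the perfection of $X^\circ$. Thus $F(X^\circ)=\colim F(X_j^\circ)$ for $F=\cR$ or $\Theta$. By Proposition \ref{Plocal} and (A1), the map $\cR(X^\circ)\to\Theta(X^\circ)$ is acyclic.

Over $K^\flat$, the map $c$ is the composite
$$\Hur\longrightarrow\cR^\gamma(X)\longrightarrow\cR(X^\circ)\times_{\Theta(X^\circ)}\Theta^\gamma(X)\longrightarrow\Theta^\gamma(X).$$
The first map is acyclic by Proposition \ref{Pforget}, the second by Lemma \ref{Lcut}, and the third by the previous paragraph. So the fibres of $c$ have the cohomology of a point over $K^\flat$, and hence over $k$.
\end{proof}

\begin{corollary}\label{Cfinite}
The stack $\Hur$ has finitely many connected components and finite cohomology groups $H^i(\Hur,\FF_\ell)$. These are the same as for a curve of the same genus in characteristic $0$, with the same $\cF$ and $\gamma$. If $\ell\nmid|G|$, every component has the $\FF_\ell$-cohomology of a point.
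\end{corollary}

\begin{proof}
By Lemma \ref{Ltheta} and obstruction theory, $\Map_\gamma(\Sigma,\Theta)$ has finitely many components. Their homotopy groups are finite, of order prime to $\ell$ if $\ell\nmid|G|$. Apply Theorem \ref{Tmain} and Corollary \ref{Czero}.
\end{proof}

\begin{corollary}\label{Cconn}
Let $\Hur^{\rm conn}\subset\Hur$ be the open substack of families whose geometric fibres are connected covers. Its $\FF_\ell$-cohomology is that of the union of the components of $\Map_\gamma(\Sigma,\Theta)$ on which $\pi_1(\Sigma)\to G/N$ is surjective.
\end{corollary}

\begin{proof}
The preimage $\Hur'$ of these components consists of the covers whose $G/N$-quotient is connected. We show that $\Hur^{\rm conn}\to\Hur'$ is an isomorphism on cohomology.

The stack $\Hur'$ is covered by the open substacks of families which are unramified along a point $x\in(X-B)(k)$. By descent, we may replace it by a finite intersection of these, for points $x_1,\ldots,x_a$. We may then pass to the $G$-torsor $\cY$ of trivializations at $x_1$. Over $K^\flat$, write $\cY=\colim\cY_\epsilon$, where in $\cY_\epsilon$ the trivialization extends over the disc of radius $\epsilon$ around $x_1$.

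Take $\epsilon$ small. Inside this disc, away from $x_1$, choose disjoint closed discs $|z_H|\le1$, one for each cyclic subgroup $H\in\cF$. Choose a connected $H$-cover of $\PP$ which is trivialized on $|z_H|\ge1/2$; one is obtained by rescaling any connected $H$-cover unramified at $\infty$. Pull it back by $1/z_H\mapsto\lambda/z_H$, for $|\lambda|\le1$. This family is trivial at $\lambda=0$ and connected elsewhere. Paste the induced $G$-covers into the chosen discs, using Lemma \ref{Lgaga}.

We obtain a homotopy $\cY_\epsilon\times\{|\lambda|\le1\}\to\cY_{\epsilon'}$ which is the inclusion at $\lambda=0$. For $\lambda\ne0$, the new monodromy group contains the old one and all the groups $H$. These groups $H$ generate $N$, so the new cover is connected. Thus the homotopy preserves connected covers and ends in them. It follows that the inverse systems $H^*(\cY_\epsilon)$ and $H^*(\cY_\epsilon^{\rm conn})$ are pro-isomorphic, and so $R\Gamma(\cY)=R\Gamma(\cY^{\rm conn})$.
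\end{proof}

\section{Example: quasi-$p$ groups.}

Suppose $G$ is generated by its $p$-subgroups, and take $n=1$. Then $N=G$, and $\Hur$ classifies purely wild covers.

\begin{corollary}\label{Cquasi}
The deformation classes of connected purely wild $G$-Galois covers of $X$ are in bijection with $H_2(G,\ZZ)[1/p]$. The stack of connected purely wild $G$-Galois covers of $\PP$, unramified and trivialized over $\infty$, has the $\FF_\ell$-cohomology of $\Omega^2\Theta$. If $G$ is perfect, then $\Theta\simeq BG^+[1/p]$.
\end{corollary}

\begin{proof}
By Lemma \ref{Ltheta}, $\Theta$ is simply connected, its homotopy groups are $\ZZ[1/p]$-modules, and it has the $\ZZ[1/p]$-homology of $BG$. For perfect $G$, the map $BG\to\Theta$ factors through $BG^+$, and these properties identify $\Theta$ with $BG^+[1/p]$. For a closed surface,
$$\pi_0\Map(\Sigma,\Theta)=\pi_2(\Theta)=H_2(G,\ZZ)[1/p].$$
For $X=\PP$, $B=\{\infty\}$ and $\gamma_\infty=1$, the mapping space is $\Omega^2\Theta$. Now apply Corollary \ref{Cconn}.
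\end{proof}

\begin{example}
Let $\Hur_0$ be a component of the stack of covers of $\PP$ in Corollary \ref{Cquasi}. Then $H^1(\Hur_0,\FF_\ell)=\mathrm{Hom}(\pi_3(\Theta),\FF_\ell)$.

If $G=S_3$ and $p=2$, then $\Theta$ is $2$-connected and $\pi_3(\Theta)=\ZZ/3$. So the stack is connected, but it carries a non-trivial \'etale $\ZZ/3$-torsor.

If $G=\mathrm{SL}_d(\FF_q)$, with $q$ a power of $p$ and $d$ large compared to $i$, then $\pi_i(\Omega^2\Theta)=K_{i+2}(\FF_q)$. By Quillen's computation \cite{Qu}, for large $d$ the stack is connected and
$$H^1(\Hur_0,\FF_\ell)=\mathrm{Hom}(\ZZ/(q^2-1),\FF_\ell).$$

If $G=A_d$, with $d\ge p$ large compared to $i$, then $\pi_i(\Omega^2\Theta)$ is the prime-to-$p$ part of the stable homotopy group of spheres $\pi_{i+2}^s$, by the Barratt--Priddy--Quillen theorem \cite{BP}. So, in a range of degrees which grows with $d$, the stack $\Hur_0$ has the $\FF_\ell$-cohomology of a component of $\Omega^{\infty+2}S^\infty$.
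\end{example}

\end{document}
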